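# Springer's theorem for reductive groups along Galois extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.—** We show that the Tits index of a simple algebraic group over an arbitrary field does not change in a finite Galois extension whose degree is prime to an explicit integer depending only on the type. For instance, an anisotropic group of type $E_8$ stays anisotropic over every Galois extension of degree prime to $30$. As an application, we reduce the Galois case of Serre's injectivity question to a property of the group of $R$-equivalence classes.

**Résumé.—** Nous établissons que l'indice de Tits d'un groupe algébrique simple, sur un corps quelconque, est invariant par toute extension galoisienne finie de degré premier à un entier explicite ne dépendant que du type. Ainsi, un groupe anisotrope de type $E_8$ le reste sur toute extension galoisienne de degré premier à $30$. Nous ramenons ensuite le cas galoisien de la question d'injectivité de Serre à une propriété du groupe des classes de $R$-équivalence.

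&nbsp;

A theorem of Springer [Spr52] says that an anisotropic quadratic form remains anisotropic over every extension of odd degree. For a (connected) reductive group $G$ over a field $k$ and a finite extension $L/k$, the corresponding problem is:

**$\mathrm{SP}_{G,L/k}$ (Springer's Problem):** *Does a minimal parabolic $k$-subgroup of $G$ remain minimal over $L$?*

Some primes have to be excluded from the degree: a compact real group splits over $\mathbb C$, and the automorphism group of an Albert division algebra becomes isotropic over a suitable cubic extension. For $G$ absolutely almost simple, put

| type | $A_n$ | $B_n,\ C_n,\ D_n\ (n\ge5)$ | $D_4,\ G_2,\ F_4,\ E_6,\ E_7$ | $E_8$ |
|---|---|---|---|---|
| $m(G)$ | $2(n+1)$ | $2$ | $6$ | $30$ |

(the restriction $n\ge 5$ concerns $D_n$ only). The question is whether $\mathrm{SP}_{G,L/k}$ has a positive answer as soon as $[L:k]$ is prime to $m(G)$.

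For the classical groups, this is the problem of isotropy of hermitian forms in odd degree extensions. Bayer-Fluckiger and Lenstra [BL90] treated hyperbolicity, Parimala, Sridharan and Suresh [PSS01] treated quaternion algebras, and Karpenko [Kar13] related the orthogonal case to isotropy after generic splitting. The closest work to ours is the recent Springer theorem of Galois type obtained by Nokhodkar [Nok26] for hermitian and generalized quadratic forms. In types $G_2$ and $F_4$, the Tits index can be read off from cohomological invariants. In general, the available results describe the index after all extensions of degree prime to a given prime have been made (see [DCG17]), and so they do not address our problem.

We work with all reductive groups at once. Let $(X,\Phi,Y,\Phi^\vee)$ be the absolute root datum of $G$. We call an odd prime $p$ *mild for $G$* if

(a) for every subset $\Psi\subset\Phi$, the groups $X/\mathbb Z\Psi$ and $Y/\mathbb Z\Psi^\vee$ have no $p$-torsion;

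(b) $G$ splits over a finite separable extension of degree prime to $p$.

Condition (a) says that $p$ is "pretty good" in the sense of Herpel. It implies that $p$ is good, and it holds for semisimple $G$ when $p$ is very good [Her13, §2]. Mildness persists under any extension of $k$. We shall see in §1.1 that, for $G$ absolutely almost simple, every prime not dividing $m(G)$ is mild. Our main result is

**Theorem A.—** *Let $G$ be a reductive group over a field $k$, and let $L/k$ be a finite Galois extension such that every prime divisor of $[L:k]$ is mild for $G$. Then every minimal parabolic $k$-subgroup of $G$ remains minimal over $L$, and $G$ has the same rank over $k$ and over $L$.*

*In particular, if $G$ is absolutely almost simple and $L/k$ is Galois of degree prime to $m(G)$, then $G$ and $G_L$ have the same Tits index.*

This settles the Galois case of the problem, in all types and all characteristics. For the classical groups it overlaps with [Nok26]; to our knowledge it is new in types $E_7$ and $E_8$. We do not settle the case of arbitrary non-Galois extensions.

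The first part of the article proves Theorem A. For $L/k$ cyclic of degree $p$, we start from a semilinear automorphism of $G_L$ which preserves a minimal parabolic subgroup. Its $p$-th power is conjugation by an element whose centralizer is a torus, and a correction inside this torus turns the automorphism into a descent datum. This step adapts the norm map of Shintani [Shi76] and Kottwitz [Kot82]. It then remains to show that the descended group is $G$ itself, which we do by moving the automorphism along a line. The use of buildings and of bundles on the line in questions of $R$-equivalence goes back to Gille [Gil97].

The second part deals with torsors. Serre asked [Ser95, §2.4] whether $H^1(k,G)\to H^1(L,G)$ is injective when $[L:k]$ is prime to the torsion primes of $G$. Call $g\in G(k)$ *$R$-trivial* if there is an $r\in G(k(x))$, defined at $0$ and $1$, with $r(0)=1$ and $r(1)=g$. These elements form a normal subgroup $RG(k)$, and the quotient is written $G(k)/R$. We obtain

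**Theorem B.—** *Let $G$ and $L/k$ be as in Theorem A. If $G(E)/R$ is solvable or locally finite for every intermediate field $E$ of $L/k$, then every $G$-torsor over $k$ having an $L$-point is trivial.*

Whether $G(E)/R$ is always commutative is a well-known question (see [Gil09]). By twisting, a positive answer would thus give Serre's injectivity for all the extensions of Theorem A. Cocycles of cyclic extensions with values in split groups were studied by Gille [Gil02], and we claim no novelty for the split case of Theorem B.

The simplest application of Theorem A concerns a group of type $E_8$: *a projective homogeneous variety under such a group has a rational point as soon as it has a point in a Galois extension of degree prime to $30$.*

## 1.— Proof of Theorem A.

Unless stated otherwise, $p$ is a prime which is mild for $G$. We write $W$ for the Weyl group, $K_s$ for a separable closure of a field $K$, and $\Gamma_K=\mathrm{Gal}(K_s/K)$. By (b), the $*$-action of $\Gamma_k$ on the based root datum of $G$ factors through a finite group of order prime to $p$.

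### 1.1.— Tori.

The three lemmas of this paragraph use only condition (a) and the fact that $p$ is odd.

**Lemma 1.—** *Let $Q\subset W$ be a $p$-subgroup. Then $Q$ lies in the Weyl group of a Levi subsystem $\Psi\subset\Phi$ whose components are of type $A$, and $X\otimes\mathbb Z_{(p)}$ has a basis permuted by $Q$.*

**Proof:** Let $V=X\otimes\mathbb R$, and let $\Psi$ be the set of roots whose coroots vanish on $V^Q$. This is a Levi subsystem, and $W(\Psi)$ is the pointwise stabilizer of $V^Q$. Hence $Q\subset W(\Psi)$, and $Q$ fixes no nonzero vector of $\mathbb R\Psi$.

Consider an irreducible component of $\Psi$. By (a), $p$ is good for it. In types $B_n$, $C_n$ and $D_n$, a $p$-subgroup of the Weyl group is conjugate into $S_n$, so it fixes a nonzero vector. In the exceptional types, the good primes dividing the order of the Weyl group are $5$ for $E_6$, $5$ and $7$ for $E_7$, and $7$ for $E_8$. Each time, a Sylow subgroup has order $p$ and lies in a subgroup $W(A_{p-1})$ of smaller rank, so it again fixes a nonzero vector. The components of $\Psi$ are therefore of types $A_{n_i-1}$. Moreover $Q$ is transitive on each set of $n_i$ letters, so $p\mid n_i$.

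Write $\alpha_{i,j,l}$ for the root $\varepsilon_j-\varepsilon_l$ of the $i$-th component. By (a), $\mathbb Z_{(p)}\Psi^\vee$ is a direct summand of $Y\otimes\mathbb Z_{(p)}$. So there is an $e_{i,1}\in X\otimes\mathbb Z_{(p)}$ which pairs with the coroots of the $i$-th component as $\varepsilon_1$ does, and trivially with those of the other components. Put $e_{i,j}=e_{i,1}-\alpha_{i,1,j}$ for $j>1$. The group $W(\Psi)=\prod S_{n_i}$ permutes the $e_{i,j}$. In the same way we get elements $f_{i,j}\in Y\otimes\mathbb Z_{(p)}$ with $f_{i,j}-f_{i,l}=\alpha_{i,j,l}^\vee$. Taking differences in $j$ and in $j'$ shows that
$$\langle e_{i,j},f_{i',j'}\rangle=\delta_{ii'}\delta_{jj'}+c_{ii'}$$
for some $c_{ii'}\in\mathbb Z_{(p)}$.

This matrix is $I+C$ with $C$ constant on blocks. Since $p$ divides all the $n_i$, we have $C^2\equiv0 \pmod p$, and $I+C$ is invertible over $\mathbb Z_{(p)}$. Thus $X\otimes\mathbb Z_{(p)}$ is the direct sum of the free module on the $e_{i,j}$ and of the common kernel of the $f_{i,j}$. This kernel is killed by $\Psi^\vee$, so $W(\Psi)$ acts trivially on it. □

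We say that a $K$-torus is *of type $G$* if its character group can be identified with $X$ in such a way that $\Gamma_K$ preserves the root datum and that its image modulo $W$ has order prime to $p$. This property persists under extension of $K$. By (b), the maximal tori of $G_K$ are of type $G$.

**Lemma 2.—** *If $T$ is a $K$-torus of type $G$, then some integer prime to $p$ kills both $H^1(K,T)$ and $T(K)/R$. In particular, $H^1(K,T)=0$ if $\Gamma_K$ is a pro-$p$ group.*

**Proof:** There is a separable extension $K'/K$, of degree $d$ prime to $p$, such that $\Gamma_{K'}$ acts on $X$ through a $p$-subgroup of $W$. By Lemma 1, $X$ contains a permutation $\Gamma_{K'}$-lattice of finite index $e$ prime to $p$. So multiplication by $e$ on $T_{K'}$ factors through a quasi-trivial torus. Such a torus has trivial $H^1$, and all its rational points are $R$-trivial because it is open in an affine space. Hence $e$ kills $H^1(K',T)$ and $T(K')/R$. The norm from $K'$ to $K$ preserves $R$-triviality, so restriction followed by corestriction shows that $de$ has the required property.

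If $\Gamma_K$ is pro-$p$, then $H^1(K,T)$ is also $p$-primary, hence zero. □

**Lemma 3.—** *Assume that $\Gamma_K$ is a pro-$p$ group and that $G$ is split over $K$. Let $N$ be the normalizer of a split maximal torus $S$.*

1/ *Every continuous homomorphism $w:\Gamma_K\to W$ lifts to a continuous homomorphism $\nu:\Gamma_K\to N(K)$ whose class in $H^1(K,G)$ is trivial.*

2/ *We have $H^1(K,G)=1$.*

**Proof:** 1/ By Lemma 1, the image of $w$ lies in $W(\Psi)=\prod S_{n_i}$. It has odd order, so its components are even permutations. Lift them to permutation matrices in $\prod\mathrm{SL}_{n_i}(K)$, and apply the homomorphism $\prod \mathrm{SL}_{n_i}\to G$ attached to $\Psi$. The resulting class is trivial because $H^1(K,\mathrm{SL}_{n_i})=1$.

2/ Every twist of $G$ has a maximal $K$-torus, so $H^1(K,N)\to H^1(K,G)$ is onto. The fibre of $H^1(K,N)\to H^1(K,W)$ over the class of $w$ is a quotient of $H^1(K,{}_\nu S)$, which vanishes by Lemma 2. This fibre therefore consists of the class of $\nu$ alone, and 1/ applies. □

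Suppose that $G$ is absolutely almost simple and that $p$ is any prime not dividing $m(G)$. Then $p$ is odd and very good, so (a) holds for $G$ and for its adjoint group $G_{\rm ad}$. Moreover, $p$ does not divide the order of the automorphism group of the Dynkin diagram. Over the fixed field of a Sylow pro-$p$ subgroup of $\Gamma_k$, the group $G$ is thus an inner form, and it is split by Lemma 3 applied to the split adjoint group. Hence $p$ is mild, as announced.

### 1.2.— Galois descent.

From now on, $L/k$ is cyclic of degree $p$, with generator $\sigma$. We work in the coset $G(L)\sigma$ of the group $G(L)\rtimes\langle\sigma\rangle$. An element $s=g\sigma$ satisfies $s^p=1$ exactly when $g$ defines a cocycle, and $H^1(L/k,G(L))$ is the set of $G(L)$-conjugacy classes $[s]$ of such elements. We regard it as a subset of $H^1(k,G)$. Conjugation by $s$ is a descent datum on $G_L$, and we write $G_s$ for the corresponding $k$-form of $G$.

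A semisimple element of $G$ is *strongly regular* if its centralizer is a maximal torus. These elements form a dense open subset of $G$, which meets every maximal torus. We call $\varphi\in G(L)\sigma$ *regular* if $\varphi^p\in G(L)$ is strongly regular, and we then write $T_\varphi$ for the centralizer of $\varphi^p$.

**Proposition 4.—** (Correction of a regular element) *If $\varphi$ is regular, there exists $t\in T_\varphi(L)$ such that $(t\varphi)^p=1$. The element $t\varphi$ is unique up to conjugation by $T_\varphi(L)$.*

**Proof:** Put $\gamma=\varphi^p$ and $T=T_\varphi$. Conjugation by $\varphi$ preserves $T$, and its $p$-th power is trivial on $T$. It therefore descends $T$ to a $k$-torus $T_0$, with $\gamma\in T_0(k)$. The action of $\Gamma_k$ on the characters of $T_0$ preserves the root datum and induces the $*$-action of $G$ modulo $W$. So $T_0$ is of type $G$. If $\mathrm N:T_0(L)\to T_0(k)$ denotes the norm, then
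$$(t\varphi)^p=\mathrm N(t)\,\gamma .$$

The group $H^1(L/k,T_0(L))\subset H^1(k,T_0)$ is killed by $p$, so it vanishes by Lemma 2. This gives uniqueness.

For existence, we must show that $\gamma$ is a norm. If it becomes one over a separable extension of degree $d$ prime to $p$, then $\gamma^d$ is a norm over $k$; since $\gamma^p$ is a norm, so is $\gamma$. We may therefore replace $k$ by the fixed field of a Sylow pro-$p$ subgroup of $\Gamma_k$. Then $G$ is split, and we use the notation of Lemma 3.

For $\tau\in\Gamma_k$ with $\tau|_L=\sigma^i$ and $0\le i<p$, define $g_\tau\in G(L)$ by $\varphi^i=g_\tau\sigma^i$. As $\gamma\in T(L)$, the set
$$\mathcal E=\bigcup_{\tau\in\Gamma_k}T(k_s)\,g_\tau\,\tau$$
is a subgroup of $G(k_s)\rtimes\Gamma_k$. It is an extension of $\Gamma_k$ by $T(k_s)$. Choose $h\in G(k_s)$ with $hTh^{-1}=S$. Then $h\mathcal Eh^{-1}$ is the preimage in $N(k_s)\rtimes\Gamma_k$ of the graph of a continuous homomorphism $\Gamma_k\to W$. By Lemma 3, this extension splits continuously. Conjugating back, we obtain a continuous cocycle $z:\Gamma_k\to G(k_s)$ with $z_\tau\in T(k_s)g_\tau$ for all $\tau$.

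On $\Gamma_L$, the cocycle $z$ takes its values in $T$, and $H^1(L,T)=0$ by Lemma 2. After modifying $z$ by an element of $T(k_s)$, we may thus assume that it is trivial on $\Gamma_L$. It is then inflated from a cocycle of $\mathrm{Gal}(L/k)$ with values in $G(L)$. The element $z_\sigma\sigma$ lies in $T(L)\varphi$ and has order $p$. □

Every regular $\varphi$ thus has a well-defined class
$$c(\varphi)=[t\varphi]\in H^1(L/k,G(L)).$$
Its formation commutes with extensions of $k$ which are linearly disjoint from $L$. The next lemma provides enough regular elements.

**Lemma 5.—** *Assume that $k$ is infinite.*

1/ *Let $P$ be a parabolic subgroup of $G_L$, possibly $G_L$ itself, normalized by $\varphi\in G(L)\sigma$. Then $b\varphi$ is regular for some $b\in RP(L)$.*

2/ *Let $s\in G(L)\sigma$ have order $p$. Then there is a $t\in RG(L)$ such that $ts$ is regular and $c(ts)=[s]$.*

**Proof:** 1/ The variety $P$ is unirational over $L$, because its Levi subgroups are [Bor91, 18.2] and its unipotent radical is an affine space. Choose a dominant morphism $f:U\to P$, with $U$ open in an affine space and $1\in f(U(L))$. The elements of $f(U(L))$ are $R$-trivial. Since the Weil restriction $R_{L/k}f$ is dominant, they are Zariski dense in $R_{L/k}P$.

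The maps $b\mapsto b_i=\varphi^ib\varphi^{-i}$, for $0\le i<p$, identify $(R_{L/k}P)_L$ with $P^p$, and
$$(b\varphi)^p=b_0b_1\cdots b_{p-1}\,\varphi^p .$$
Here $\varphi^p\in P(L)$, because $P$ is its own normalizer. Hence strong regularity of $(b\varphi)^p$ is a nonempty open condition, and some $b\in f(U(L))$ satisfies it.

2/ Let $T_1$ be a maximal $k$-torus of $G_s$. It is unirational, so $RT_1(k)$ is dense in $T_1$. Choose $t\in RT_1(k)$ with $t^p$ strongly regular. As $t$ commutes with $s$, we have $(ts)^p=t^p$. Thus $ts$ is regular, with torus $(T_1)_L$, and $c(ts)=[s]$. □

### 1.3.— Moving along a line.

We shall prove the following statement by induction on $d$, the case $d=0$ being trivial.

$(\mathrm S_d)$ *Let $H$ be a reductive group of dimension at most $d$ over any field $\kappa$, for which $p$ is mild, and let $\kappa'/\kappa$ be cyclic of degree $p$. Then $H$ has a parabolic $\kappa$-subgroup which is minimal over $\kappa'$.*

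We first recall what we need from Bruhat–Tits theory. Let $O$ be a complete discrete valuation ring containing $k$, with fraction field $K$ and residue field $\kappa$. Let $\widetilde K$ be the maximal unramified extension of $K$, let $\widetilde O$ be its valuation ring, and put $\Delta=\mathrm{Gal}(\widetilde K/K)=\Gamma_\kappa$. The group $G$ splits over $\widetilde K$. The group $G(\widetilde K)\rtimes\Delta$ acts by isometries on the building $\mathcal B$ of $G_{\rm ad}$ over $\widetilde K$. We write $o$ for the point fixed by $G(\widetilde O)\rtimes\Delta$.

1/ There is a natural $\Delta$-equivariant homomorphism $\omega:G(\widetilde K)\to Y/\mathbb Z\Phi^\vee$. Let $G^\circ$ be its kernel. Each closed alcove meets each $G^\circ$-orbit in exactly one point. The stabilizer in $G^\circ$ of a point $y$ is its parahoric subgroup, which is $G(\widetilde O)$ for $y=o$.

2/ The parahoric group scheme of $y$ has a reductive quotient $H_y$ over $\kappa_s$, with root datum $(X,\Phi_y,Y,\Phi_y^\vee)$ for some $\Phi_y\subset\Phi$. The facets whose closure contains $y$ correspond to the parabolic subgroups of $H_y$, by a bijection which reverses the order. These constructions are compatible with semilinear automorphisms.

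3/ If $\Phi_y=\Phi$, then $y\in G_{\rm ad}(\widetilde K)\,o$. The stabilizer of $o$ in $G_{\rm ad}(\widetilde K)$ is $G_{\rm ad}(\widetilde O)$.

4/ A group of isometries of $\mathcal B$ with a finite orbit has a fixed point.

5/ If $K'/K$ is finite and unramified, then $G^\circ\cap G(K')$ acts transitively on the facets which are maximal among those stable under $\mathrm{Gal}(\widetilde K/K')$.

These facts hold for any residue field; see [BT72], [BT84, §§4.6, 5.1, 5.2] and [Pra20].

**Lemma 6.—** (Absence of ramification) *Let $n=\dim G$, and let $\xi\in H^1(K,G)$ become trivial over $K\otimes_kL$.*

(i) *If $(\mathrm S_{n-1})$ holds, the image of $\xi$ in $H^1(K,G_{\rm ad})$ comes from $H^1(O,G_{\rm ad})$.*

(ii) *If $(\mathrm S_n)$ holds, $\xi$ comes from $H^1(O,G)$.*

**Proof:** If $K'=K\otimes_kL$ is not a field, it is a product of copies of $K$, and $\xi$ is trivial. Otherwise $K'/K$ is unramified, and its residue extension $\kappa'/\kappa$ is cyclic of degree $p$. Put $\Delta'=\mathrm{Gal}(\widetilde K/K')$. Represent $\xi$ by a cocycle $(g_\tau)_{\tau\in\Delta}$ inflated from $\mathrm{Gal}(K'/K)$, with values in $G(K')$. The twisted action $\tau*y=g_\tau\,\tau(y)$ of $\Delta$ on $\mathcal B$ agrees with the standard action on $\Delta'$.

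*First point: every $g_\tau$ lies in $G^\circ$.* The group $\Delta$ acts on $Y/\mathbb Z\Phi^\vee$ through a group of order prime to $p$, so $\Delta$ and $\Delta'$ have the same invariants there. The elements $\omega(g_\tau)$ are fixed by $\Delta'$, hence by $\Delta$. Thus $\tau\mapsto\omega(g_\tau)$ is a homomorphism from a group of order $p$, and it is trivial by (a).

The twisted orbit of $o$ is finite, so the twisted action has a fixed point $z$. This action descends $H_z$ to a reductive $\kappa$-group $H$.

*Second point: $p$ is mild for $H$.* Condition (a) passes from $\Phi$ to $\Phi_z$. For (b), let $\Delta_p$ be a Sylow pro-$p$ subgroup of $\Delta$, with fixed fields $K_p\subset\widetilde K$ and $\kappa_p\subset\kappa_s$. A separable splitting field of $G$ of degree prime to $p$ embeds in $\kappa_p$, hence in $K_p$ by Hensel's lemma. So $G$ splits over $K_p$, and the apartment of a split maximal $K_p$-torus is fixed pointwise by $\Delta_p$.

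Choose $h\in G^\circ$ such that $y=h^{-1}z$ lies in this apartment. For $\tau\in\Delta_p$, the element $h^{-1}g_\tau\tau(h)$ lies in $G^\circ$ and fixes $y$. It therefore belongs to the parahoric subgroup of $y$. Reducing this cocycle, we see that $H_{\kappa_p}$ is the twist of the split $\kappa_p$-group $H_y$ by a class in $H^1(\kappa_p,H_y)$. That class is trivial by Lemma 3. Hence $H$ splits over $\kappa_p$, which gives (b).

*Third point: if $\dim H=n$, the conclusion of* (i) *holds.* In this case $z=h\,o$ with $h\in G_{\rm ad}(\widetilde K)$. The cocycle $h^{-1}g_\tau\tau(h)$ fixes $o$, so it takes its values in $G_{\rm ad}(\widetilde O)$.

*Fourth point: if $(\mathrm S_{\dim H})$ holds, then $\xi$ comes from $H^1(O,G)$.* By the second point, $H$ has a parabolic $\kappa$-subgroup which is minimal over $\kappa'$. The corresponding facet $C$ is stable under the twisted action of $\Delta$. It is also maximal among the $\Delta'$-stable facets, since a larger one would give a smaller parabolic $\kappa'$-subgroup of $H$.

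The point $o$ lies in the closure of some maximal $\Delta'$-stable facet. By fact 5/, the closure $\overline C$ thus contains a point $h\,o$ with $h\in G^\circ$. By fact 1/, this is the only point of $\overline C\cap G^\circ o$. The twisted action preserves $\overline C$, and it preserves $G^\circ o$ by the first point. Hence it fixes $h\,o$. The cocycle $h^{-1}g_\tau\tau(h)$ then lies in $G^\circ$ and fixes $o$, so it takes its values in $G(\widetilde O)$.

*Conclusion.* We have $\dim H\le n$. Assertion (ii) follows from the fourth point. Assertion (i) follows from the third point if $\dim H=n$, and from the fourth otherwise. □

We shall also use the theorem of Raghunathan and Ramanathan [RR84]: *a torsor under a reductive $k$-group over $\mathbb A^1_k$ which becomes trivial over $\mathbb A^1_{k_s}$ comes from $k$.*

**Proposition 7.—** (Constancy) *Let $n=\dim G$, and let $\varphi_0,\varphi_1\in G(L)\sigma$ be regular elements such that $\varphi_1\varphi_0^{-1}\in RG(L)$.*

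(i) *If $(\mathrm S_{n-1})$ holds, then $c(\varphi_0)$ and $c(\varphi_1)$ have the same image in $H^1(k,G_{\rm ad})$.*

(ii) *If $(\mathrm S_n)$ holds, then $c(\varphi_0)=c(\varphi_1)$.*

**Proof:** Put $G'=G_{\rm ad}$ in case (i) and $G'=G$ in case (ii). Choose $r\in G(L(x))$ with $r(0)=1$ and $r(1)=\varphi_1\varphi_0^{-1}$. The element $\varphi=r\varphi_0\in G(L(x))\sigma$ is regular, because its value at $0$ is. Proposition 4, applied over $k(x)$, gives a class $c(\varphi)\in H^1(k(x),G)$ which becomes trivial over $L(x)$.

Let $a\in\{0,1\}$ and $O=k[[x-a]]$. The element $\varphi^p$ is a point of the strongly regular locus over $O\otimes_kL$. Its centralizer is therefore a torus over this ring, which $\varphi$ descends to an $O$-torus $\mathcal T$. The norm morphism $R_{(O\otimes L)/O}\mathcal T_{O\otimes L}\to\mathcal T$ is smooth. The equation $\mathrm N(t)\varphi^p=1$ has a solution modulo $x-a$ by Proposition 4, so it has one over $O$ by Hensel's lemma. Thus, over $k((x-a))$, the class $c(\varphi)$ extends to a $G$-torsor over $O$ with closed fibre $c(\varphi_a)$.

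At every other closed point of $\mathbb A^1_k$, Lemma 6 shows that the $G'$-torsor induced by $c(\varphi)$ extends over the completed local ring. Spread this torsor out over an open subset of $\mathbb A^1_k\setminus\{0,1\}$, and glue in the local extensions at the finitely many missing points. We obtain a $G'$-torsor $\mathcal P$ over $\mathbb A^1_k$ whose fibres at $0$ and $1$ are induced by $c(\varphi_0)$ and $c(\varphi_1)$.

Over $k_s$, the torsor $\mathcal P$ is generically trivial. As the flag variety is proper, it admits a reduction to a Borel subgroup over the whole of $\mathbb A^1_{k_s}$. It is then trivial, since $\mathbb G_m$-torsors and $\mathbb G_a$-torsors on the affine line are. By [RR84], $\mathcal P$ comes from $k$, so its fibres at $0$ and $1$ are isomorphic. □

**Theorem 8.—** *The statement $(\mathrm S_n)$ holds for all $n$.*

**Proof:** Assume $(\mathrm S_{n-1})$, and let $G$ have dimension $n$. If $k$ is finite, $G$ has a Borel $k$-subgroup and there is nothing to prove. Let $k$ be infinite.

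Let $P$ be a minimal parabolic subgroup of $G_L$. The minimal parabolic subgroup $\sigma(P)$ is conjugate to $P$ [Bor91, 20.9]. The variety of parabolic subgroups of the opposite type is $L$-rational, so some parabolic $L$-subgroup $P^-$ is opposite to both $P$ and $\sigma(P)$. Consequently $P=u\,\sigma(P)\,u^{-1}$ for an $L$-point $u$ of the unipotent radical of $P^-$. This radical is an affine space, so $u\in RG(L)$.

The element $u\sigma$ normalizes $P$. By Lemma 5, there is a $b\in RP(L)$ such that $\varphi_1=bu\sigma$ is regular. The semisimple element $\varphi_1^p$ lies in $P$, hence geometrically in a maximal torus of $P$, and this torus must be its centralizer. So $T_{\varphi_1}\subset P$. The element $s=t\varphi_1$ of Proposition 4 therefore normalizes $P$, and $P$ descends to a parabolic $k$-subgroup of $G_s$.

By Lemma 5 again, there is a regular $\varphi_0\in RG(L)\sigma$ such that $c(\varphi_0)=[\sigma]$ is the trivial class. We have $\varphi_1\varphi_0^{-1}\in RG(L)$. By Proposition 7 (i), the class $[s]=c(\varphi_1)$ is trivial in $H^1(k,G_{\rm ad})$. Hence $G_s\simeq G$, and $G$ has a parabolic $k$-subgroup which is minimal over $L$. □

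Now let $L/k$ be as in Theorem A. Its Galois group has odd order, so it is solvable [FT63], and $L/k$ is a tower of cyclic extensions of prime degree. At each step, Theorem 8 gives a parabolic subgroup which remains minimal. As minimal parabolic subgroups are conjugate, they all remain minimal.

Let $M$ be a Levi $k$-subgroup of a minimal parabolic $k$-subgroup. Over $k$ as over $L$, the rank of $G$ is the dimension of the largest split subtorus of the centre of $M$. The Galois action on the characters of this centre factors through the $*$-action of $G$, whose image has order prime to $[L:k]$. Thus $\Gamma_k$ and $\Gamma_L$ have the same image, and the two ranks are equal. For the same reason, they have the same orbits on the Dynkin diagram. Together with the remark after Lemma 3, this proves Theorem A.

## 2.— Applications to Galois cohomology.

Since $(\mathrm S_n)$ is now known, Proposition 7 (ii) holds unconditionally. It determines the torsors which are trivialized by a cyclic extension of mild prime degree.

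**Theorem 9.—** *Let $k$ be infinite, and let $L/k$ be cyclic of prime degree $p$, with $p$ mild for $G$. Then every element of $G(L)/R$ has finite order prime to $p$, and the natural map*
$$H^1(L/k,G(L))\longrightarrow H^1(L/k,G(L)/R)$$
*is bijective.*

**Proof:** The subgroup $RG(L)$ is Zariski dense in $G_L$, so each of its cosets contains a strongly regular element. Such an element lies in a maximal $L$-torus, and Lemma 2 gives the first assertion.

Let $s,s'\in G(L)\sigma$ have order $p$ and the same class in $H^1(L/k,G(L)/R)$. After conjugating $s'$, we may assume that $s's^{-1}\in RG(L)$. Lemma 5 gives regular elements $\varphi,\varphi'\in RG(L)s$ with $c(\varphi)=[s]$ and $c(\varphi')=[s']$. By Proposition 7 (ii), $[s]=[s']$. So the map is injective.

For surjectivity, let $\overline\varphi\in(G(L)/R)\sigma$ have order $p$. By Lemma 5, it has a regular lift $\varphi$. Let $s=t\varphi$ be as in Proposition 4. The image $A$ of $T_\varphi(L)$ in $G(L)/R$ is an abelian group normalized by $\overline\varphi$. By Lemma 2, it is killed by an integer prime to $p$, so $H^1(\langle\overline\varphi\rangle,A)=0$. The elements $\overline s=\overline t\,\overline\varphi$ and $\overline\varphi$ both have order $p$, and they are therefore conjugate under $A$. □

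We can now prove Theorem B. For finite $k$ it follows from Lang's theorem, so let $k$ be infinite. Going down a tower of cyclic extensions, we may assume that $L/k$ has prime degree $p$. By Theorem 9, $G(L)/R$ is a torsion group with no element of order $p$. A solvable torsion group is locally finite, so $G(L)/R$ is locally finite under either hypothesis.

Two elements of order $p$ in $(G(L)/R)\sigma$ then lie in a finite group $A\rtimes\langle\sigma\rangle$ with $|A|$ prime to $p$. By Sylow's theorem, they are conjugate under $A$. Thus $H^1(L/k,G(L)/R)$ is trivial, and so is $H^1(L/k,G(L))$. This proves Theorem B.

For quasi-split groups, the existence of norms of conjugacy classes is studied in [Kot82]. Our method gives a statement which allows anisotropic groups.

**Corollary 10.—** *Let $L/k$ be cyclic of prime degree $p$, with generator $\sigma$ and with $p$ mild for $G$. Let $g\in RG(L)$. If $\gamma=g\,\sigma(g)\cdots\sigma^{p-1}(g)$ is strongly regular, then $\gamma$ is conjugate under $G(L)$ to an element of $G(k)$.*

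**Proof:** Put $\varphi=g\sigma$. The class $c(\varphi)$ is trivial: this follows from Lemma 5 and Proposition 7 (ii) if $k$ is infinite, and from Lang's theorem otherwise. So $t\varphi=h\sigma h^{-1}$ for some $t\in T_\varphi(L)$ and $h\in G(L)$. Since $\gamma=\varphi^p$ commutes with $t\varphi$, the element $h^{-1}\gamma h$ is fixed by $\sigma$. □

Here are some cases in which the hypothesis of Theorem B is automatic.

**Proposition 11.—** *Let $G$ and $L/k$ be as in Theorem A. The map $H^1(k,G)\to H^1(L,G)$ has trivial kernel in each of the following cases:*

1/ *$G$ becomes quasi-split over $L$;*

2/ *some parabolic $k$-subgroup of $G$, possibly $G$ itself, has a Levi subgroup which is a $k$-rational variety.*

**Proof:** We may assume that $k$ is infinite. Let $M$ be a Levi subgroup of a parabolic $k$-subgroup, and let $E$ be an intermediate field of $L/k$. Every coset of $RG(E)$ meets the big cell $U^-MU$, and the points of $U(E)$ and $U^-(E)$ are $R$-trivial. Hence $M(E)/R\to G(E)/R$ is onto.

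1/ By Theorem A, $G$ is quasi-split over $k$. We can take $M$ to be a torus, so $G(E)/R$ is abelian.

2/ A dense open subset $V$ of $M$ is isomorphic to an open subset of an affine space. The quotient of two points of $V(E)$ is $R$-trivial, and every element of $M(E)$ is such a quotient. So $G(E)/R$ is trivial.

In both cases, Theorem B applies. □

We close by pointing out where the Galois hypothesis is used. For a cyclic extension, the failure of a semilinear automorphism $\varphi$ to be a descent datum is measured by the single element $\varphi^p$. Its centralizer is a torus, and restriction and corestriction are available there. For a general extension, isomorphisms chosen between the conjugates of a parabolic subgroup fail to be compatible along many independent loops. The resulting elements need not commute, and there is no torus in which to make the correction. For this reason our method does not reach Springer's Problem for arbitrary non-Galois extensions, even for orthogonal involutions.

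## References

[BL90] E. Bayer-Fluckiger and H. W. Lenstra, Jr. Forms in odd degree extensions and self-dual normal bases. *Amer. J. Math.*, 112:359–373, 1990.

[Bor91] A. Borel. *Linear algebraic groups*. Graduate Texts in Mathematics, 126. Springer, second edition, 1991.

[BT72] F. Bruhat and J. Tits. Groupes réductifs sur un corps local, I. *Publ. Math. IHÉS*, 41:5–251, 1972.

[BT84] F. Bruhat and J. Tits. Groupes réductifs sur un corps local, II. *Publ. Math. IHÉS*, 60:5–184, 1984.

[DCG17] C. De Clercq and S. Garibaldi. Tits $p$-indexes of semisimple algebraic groups. *J. London Math. Soc.*, 95:567–585, 2017.

[FT63] W. Feit and J. G. Thompson. Solvability of groups of odd order. *Pacific J. Math.*, 13:775–1029, 1963.

[Gil97] P. Gille. La $R$-équivalence sur les groupes algébriques réductifs définis sur un corps global. *Publ. Math. IHÉS*, 86:199–235, 1997.

[Gil02] P. Gille. An invariant of elements of finite order in semisimple simply connected algebraic groups. *J. Group Theory*, 5:177–197, 2002.

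[Gil09] P. Gille. Le problème de Kneser-Tits. Séminaire Bourbaki, exposé 983. *Astérisque*, 326:39–81, 2009.

[Her13] S. Herpel. On the smoothness of centralizers in reductive groups. *Trans. Amer. Math. Soc.*, 365:3753–3774, 2013.

[Kar13] N. A. Karpenko. Isotropy of orthogonal involutions. *Amer. J. Math.*, 135:1–15, 2013.

[Kot82] R. E. Kottwitz. Rational conjugacy classes in reductive groups. *Duke Math. J.*, 49:785–806, 1982.

[Nok26] A. H. Nokhodkar. A Galois-type Springer theorem for hermitian and generalized quadratic forms. arXiv:2611.06177, 2026.

[Pra20] G. Prasad. A new approach to unramified descent in Bruhat-Tits theory. *Amer. J. Math.*, 142:215–253, 2020.

[PSS01] R. Parimala, R. Sridharan and V. Suresh. Hermitian analogue of a theorem of Springer. *J. Algebra*, 243:780–789, 2001.

[RR84] M. S. Raghunathan and A. Ramanathan. Principal bundles on the affine line. *Proc. Indian Acad. Sci. Math. Sci.*, 93:137–145, 1984.

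[Ser95] J.-P. Serre. Cohomologie galoisienne : progrès et problèmes. Séminaire Bourbaki, exposé 783. *Astérisque*, 227:229–257, 1995.

[Shi76] T. Shintani. Two remarks on irreducible characters of finite general linear groups. *J. Math. Soc. Japan*, 28:396–414, 1976.

[Spr52] T. A. Springer. Sur les formes quadratiques d'indice zéro. *C. R. Acad. Sci. Paris*, 234:1517–1519, 1952.
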